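\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=.9in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{remark}[lem]{Remark}
\newtheorem{definition}[lem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Spiral waves with arbitrary twist]{Spiral wave solutions to $\lambda$--$\omega$ systems and the complex Ginzburg-Landau equation with arbitrary twist}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the planar complex Ginzburg-Landau equation has infinitely many Archimedean spiral waves with any prescribed number of arms whenever its two dispersion coefficients differ. Earlier existence theorems require the difference, or twist, to be small. The result extends to analytic $\lambda$--$\omega$ systems with a monotone dispersion relation. The spirals have small amplitude and wide cores. They are found by applying a slow manifold construction, a monotone energy, and a degree argument to a third order profile equation of capillary type.
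\end{abstract}

\maketitle

\section{Introduction}

The complex Ginzburg-Landau equation
\begin{equation}\label{cgl}
 \partial_t A=A+(1+i\alpha)\Delta A-(1+i\beta)|A|^2A,\qquad \alpha,\beta\in\R,
\end{equation}
governs the amplitude $A:\R\times\R^2\to\C$ of an extended medium near the onset of oscillations. Its derivation and phenomenology are reviewed by Aranson and Kramer \cite{AK}. It is the main example of a $\lambda$--$\omega$ system, by which we mean an equation
\begin{equation}\label{lo}
 \partial_t A=(1+i\alpha)\Delta A+\bigl(\lambda(|A|^2)+i\omega(|A|^2)\bigr)A .
\end{equation}
We always assume that $\lambda$ and $\omega$ are real analytic on a neighborhood of $[0,1]$, that $\lambda>0$ on $[0,1)$, and that $\lambda(1)=0$. For each $b\in(0,1)$ there is then a plane wave $\sqrt b\,e^{i(kx_1+\Omega(b)t)}$, where $k^2=\lambda(b)$ and
\[
 \Omega=\omega-\alpha\lambda .
\]
We call $\Omega'$ the twist. In the case of \eqref{cgl} it is the constant $\alpha-\beta$.

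The characteristic pattern of such media is the rotating spiral. An \emph{Archimedean spiral wave} with winding number $n\in\mathbb Z$ is a smooth solution which in polar coordinates has the form
\begin{equation}\label{spiral}
 A=\sqrt b\,u(r)e^{i(n\theta+\Omega(b)t)},\quad\text{with}\quad \lim_{r\to\infty}|u(r)|=1\ \text{ and }\ \lim_{r\to\infty}\frac{u'(r)}{u(r)}=ik ,
\end{equation}
for some $b\in(0,1)$ and $k=\pm\sqrt{\lambda(b)}$. It has $|n|$ arms, and for $n=0$ it is called a target pattern. The number $b$ is part of the unknown.

When the twist vanishes, \eqref{cgl} has the Ginzburg-Landau vortices, whose arms are straight. Greenberg \cite{Greenberg} and Kopell and Howard \cite{KH} showed that a small twist bends these into spirals. Hagan \cite{Hagan} found the selected wavenumber by formal asymptotics and computed spirals at larger twist, and his asymptotic formula was proved by Aguareles, Baldom\'a, and M-Seara \cite{ABS}. To our knowledge all existence proofs for \eqref{spiral} need the twist to be small, and existence for general twist has remained open since those first papers. We settle it here.

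Inserting \eqref{spiral} into \eqref{lo} gives the profile equation
\begin{equation}\label{profile}
 u''+\frac{u'}r-\frac{n^2}{r^2}u+\bigl(R(|u|^2)-iS(|u|^2)\bigr)u=0,
\end{equation}
with the $b$-dependent coefficients
\begin{equation}\label{coeffs}
 S(\rho)=\frac{\Omega(b)-\Omega(b\rho)}{1+\alpha^2}\ \text{ and }\ R(\rho)=\lambda(b\rho)-\alpha S(\rho).
\end{equation}
In terms of $\rho=|u|^2$ and $v=\im(u'/u)$ this reads
\begin{equation}\label{hydro}
 (r\rho v)'=r\rho S(\rho)\ \text{ and }\ v^2+\frac{n^2}{r^2}-R(\rho)=\frac{\Delta\sqrt\rho}{\sqrt\rho}.
\end{equation}
These are the mass balance and Bernoulli law for a steady capillary fluid layer of height $\rho$ and radial velocity $v$, fed by a source. A spiral is thus a circular bore, and capillarity makes its equation third order. Meng and Tice \cite{MT} faced a third order equation of this kind for bores in the viscous Saint-Venant system. They replaced the phase plane by a slow manifold \cite{Fenichel} in one regime, and by a monotone energy and topological degree in another, building on \cite{BCDS}. We take the idea of a monotone energy from their paper, but here it is used together with complex continuation and a winding argument.

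\begin{thm}[Proved in Section \ref{sec_wind}]\label{main}
Fix $\alpha\in\R$ and $n\in\mathbb Z$. Suppose that $\Omega'$ has no zero in $[0,1)$, and let $\iota\in\{-1,1\}$ be its sign. Then there is a sequence $b_l\to0$ in $(0,1)$ such that \eqref{lo} has an Archimedean spiral wave \eqref{spiral} with $b=b_l$. Its profile $u_l$ has the following properties.
\begin{enumerate}
\item The wavenumber at infinity is $k=\iota\sqrt{\lambda(b_l)}$.
\item For all $r>0$ we have $u_l(r)\ne0$ and $\iota\im(u_l'(r)/u_l(r))>0$.
\item There are radii $r_l$ with $b_lr_l\to\infty$ such that
\[
 \lim_{l\to\infty}\ \sup_{r\ge0}\left||u_l(r)|^2-\frac12-\frac12\tanh\left(\frac{|\Omega'(0)|\,b_l\,(r-r_l)}{2(1+\alpha^2)\sqrt{\lambda(0)}}\right)\right|=0 .
\]
\end{enumerate}
\end{thm}

For the Ginzburg-Landau equation this decides existence at every point of the parameter plane.

\begin{thm}[Proved in Section \ref{sec_wind}]\label{main_cgl}
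Let $\alpha,\beta\in\R$ and $n\in\mathbb Z$. Equation \eqref{cgl} has an Archimedean spiral wave with winding number $n$ if and only if $\alpha\ne\beta$. In that case it has infinitely many, with distinct wavenumbers.
\end{thm}

In particular, the wavenumber of a spiral is not determined by $\alpha$, $\beta$, and $n$.

\begin{remark}
These solutions form a new family, in which a wide and nearly quiescent core is surrounded by a front. They are not the spirals with narrow cores seen in simulations, and we do not expect them to be stable. We do not prove that the branch issuing from the vortex continues to every twist.
\end{remark}

The proof compares two solutions of \eqref{profile}, one regular at the origin and one converging at infinity, each with a front at a large rescaled radius $L$. Their mismatch is a complex number $D(\ep,L)$, where $\ep$ is comparable to $b$. Heuristically, $D$ is the sum of an inward wave proportional to $e^{-2(\ep+i)L}$, required by regularity at the origin, and a wave reflected by the front. The reflection is exponentially small in $1/\ep$, and we never compute it. An energy argument shows that it is nonzero for a dense set of $\ep$ (Section \ref{sec_front}). We construct both solutions for complex $\ep$ (Section \ref{sec_small}), which limits how fast the phase of $D$ can turn as $\ep$ varies. It cannot keep up with $e^{-2iL}$, and this forces $D$ to vanish (Section \ref{sec_wind}).

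We end with some further references. Cohen, Neu, and Rosales \cite{CNR} constructed logarithmic spirals for special $\lambda$--$\omega$ systems. Spirals on bounded domains, where there is no condition at infinity, appear in \cite{PET,Dai}. Scheel \cite{Scheel} carried the small twist spirals over to reaction-diffusion systems near a Hopf bifurcation, and Sandstede and Scheel \cite{SS} developed a general theory for spirals that are assumed to exist. The ODE of Section \ref{sec_front} is the standard one for coherent structures \cite{vSH}. Solving along complex rays is classical \cite{Wasow}, and the use of complex continuation to see an exponentially small mismatch is familiar from \cite{AM,KS}. Lemma \ref{jensen} uses Backlund's device from the theory of the zeta function \cite[Section 9.4]{Titchmarsh}.

Complex conjugation changes the signs of $\alpha$, $\omega$, and $\Omega$, and reflection changes the sign of $n$. From now on we therefore assume that $\Omega'>0$ on $[0,1)$ and $n\ge0$, and we set $k=\sqrt{\lambda(b)}$. Then $S(\rho)$ has the sign of $1-\rho$.

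\section{Flat fronts and arbitrary amplitude}\label{sec_front}

Far from the origin, \eqref{profile} reduces to
\begin{equation}\label{flat_u}
 u''+\bigl(R(|u|^2)-iS(|u|^2)\bigr)u=0 .
\end{equation}
This section shows that, for a dense set of $b$, no front of this equation joins the rest state to the plane wave. With $\rho=|u|^2$ and $u'/u=y+iv$, it becomes
\begin{equation}\label{flat}
 \rho'=2y\rho,\qquad y'=v^2-y^2-R(\rho),\qquad v'=S(\rho)-2yv .
\end{equation}
Since $S(0)>0$, there are unique $y_0,v_0>0$ with $(y_0+iv_0)^2=-R(0)+iS(0)$. The points $Z_-=(0,y_0,v_0)$ and $Z_+=(1,0,k)$ are equilibria.

\begin{lem}\label{equilibria}
For each $b\in(0,1)$ both equilibria are hyperbolic. The unstable manifold of $Z_-$ and the stable manifold of $Z_+$ are curves, and their tangents at the equilibria have nonzero $\rho$-component.
\end{lem}
\begin{proof}
The eigenvalues at $Z_-$ are $2y_0$ and $-2y_0\pm2iv_0$, and the last two belong to the invariant plane $\rho=0$. At $Z_+$ the characteristic polynomial is
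\[
 \sigma^3+\bigl(4k^2+2R'(1)\bigr)\sigma-4kS'(1).
\]
As $S'(1)<0$, it has a negative root. The other two roots have positive sum and positive product, hence positive real parts. If an eigenvector at $Z_+$ had no $\rho$-component, then the first two linearized equations would force it to vanish.
\end{proof}

\begin{definition}
A front is a solution of \eqref{flat} on $\R$, with $0<\rho<1/b$ and $v>0$, that tends to $Z_\pm$ at $\pm\infty$. We write $\mathcal F$ for the set of $b\in(0,1)$ for which a front exists.
\end{definition}

A monotone energy gives uniform bounds on fronts.

\begin{lem}\label{energy}
Along a front we have $\rho<1$, and the flux $j=\rho v$ satisfies $j'=\rho S(\rho)>0$. The associated solution of \eqref{flat_u} is bounded in $C^3_b(\R)$ by a constant independent of $b$.
\end{lem}
\begin{proof}
The system gives $j'=\rho S$, $(\rho y^2)'=\rho'(v^2-R)$, and $(\rho v^2)'=2jS-\rho'v^2$. Hence
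\[
 \mathcal E=\rho y^2+\rho v^2-j^2+\int_1^\rho R(s)\,ds\quad\text{satisfies}\quad \mathcal E'=2j(1-\rho)S(\rho)\ge0 .
\]
Since $\mathcal E\to0$ at $+\infty$, we have $\mathcal E\le0$. If $\mathcal E$ vanished at some point, then $\rho$ would equal $1$ from there on and the solution would be $Z_+$. So $\mathcal E<0$. But $\mathcal E=y^2$ wherever $\rho=1$, and therefore $\rho<1$ everywhere. The bounds on the derivatives of $u$ follow from $|u|\le1$, equation \eqref{flat_u}, and interpolation.
\end{proof}

\begin{thm}\label{no_front}
The set $\mathcal F$ contains no interval.
\end{thm}
\begin{proof}
The argument has three steps.

\emph{Step 1: $\mathcal F$ is closed in $(0,1)$.} Take fronts whose parameters converge to $b\in(0,1)$, translated so that $j(0)=k/2$. By Lemma \ref{energy}, a subsequence converges in $C^2_{\mathrm{loc}}$ to a solution $u$ of \eqref{flat_u} with $|u|\le1$. Its flux $j=\im(\bar uu')$ is nondecreasing and satisfies $0\le j\le k$ and $j(0)=k/2$.

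The function $j'=\rho S(\rho)$ is integrable and uniformly continuous, so at each end of the line $\rho$ tends to $0$ or to $1$. In the first case $(u,u')\to0$ and $j\to0$. In the second case $\rho',\rho''\to0$ by interpolation, so \eqref{flat} gives $y\to0$ and $v\to k$, and then $j\to k$. The monotonicity of $j$ shows that the first case occurs at $-\infty$ and the second at $+\infty$. As $u$ vanishes on no interval, $j>0$ everywhere, and so $\rho,v>0$. Finally, $(u,u')$ lies on the unstable manifold of the origin for \eqref{flat_u}, which is tangent to $\{u'=(y_0+iv_0)u\}$. Hence $(\rho,y,v)\to Z_-$ at $-\infty$, and $b\in\mathcal F$.

\emph{Step 2: The interior of $\mathcal F$ is closed in $(0,1)$.} Let $b_1\in(0,1)$ be a limit of interior points. By Step 1 there is a front at $b_1$. Every front is at once the branch of the unstable curve of $Z_-$ that enters $\{\rho>0\}$ and the branch of the stable curve of $Z_+$ that enters $\{\rho<1\}$. It crosses the surface $\{\rho v=k/2\}$ exactly once, and transversally.

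For an analytic family of vector fields, the local invariant manifolds of a hyperbolic equilibrium are analytic in the parameter, since the Lyapunov-Perron iteration converges uniformly for nearby complex parameters. Following the two branches to the surface therefore defines points $Z^u(b)$ and $Z^s(b)$ that are analytic for $b$ near $b_1$. They agree when $b\in\mathcal F$, hence on an interval, and hence for all $b$ near $b_1$. The resulting heteroclinic orbits stay close to the closure of the front at $b_1$, on which $v>0$ and $\rho\le1$. They are thus fronts, and $b_1$ is an interior point.

\emph{Step 3: There is no front for $b$ near $1$.} By Lemma \ref{energy}, every front has $|\rho'|\le C$, so that
\[
 \sqrt{\lambda(b)}=\int_\R\rho S(\rho)\,dr\ge\frac1C\int_0^1sS(s)\,ds .
\]
As $b\to1$ the left side tends to zero and the right side has a positive limit. Thus $\mathcal F\neq(0,1)$, and by Step 2 and connectedness its interior is empty.
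\end{proof}

\section{Small amplitude and large core radius}\label{sec_small}

We now build the two solutions that will be matched. We first rescale \eqref{profile} and write it in a form that is holomorphic in $b$.

Set $V_\pm=R\mp iS$. These functions are holomorphic for $|\rho|<100$ and small complex $b$. Define $m$ and $\ep$ by
\[
 V_\pm(0)^{1/2}=m(1\mp i\ep),\quad\text{and put}\quad \zeta_\pm=\ep\pm i .
\]
Then $m$ and $\ep$ are holomorphic in $b$ and real for real $b$, with $m=\sqrt{\lambda(0)}+O(b)$ and $2m^2\ep=S(0)$. In particular,
\begin{equation}\label{eps_b}
 m\ep=\frac{\Omega'(0)\,b}{2(1+\alpha^2)\sqrt{\lambda(0)}}+O(b^2),
\end{equation}
so we may take $\ep$ as the parameter in place of $b$. Define $N_\pm$ and $M$ by
\[
 \ep\rho N_\pm(\rho)=\frac{V_\pm(0)-V_\pm(\rho)}{m^2}\ \text{ and }\ \rho M(\rho)=1-\frac{S(\rho)}{S(0)} .
\]
The difference $V_\pm(0)-V_\pm(\rho)$ is a function of $b\rho$ alone. Hence $N_\pm$ is a constant plus $O(\ep)$, and $M=1+O(\ep)$, in $C^1(\{|\rho|\le50\})$. Moreover $N_--N_+=4iM$.

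With $x=mr$ and $\nu=n^2-1/4$, consider the system
\begin{equation}\label{Usys}
 U_\pm''=\Bigl(\zeta_\pm^2+\frac{\nu}{x^2}+\ep\rho N_\pm(\rho)\Bigr)U_\pm,\qquad \rho=\frac{U_+U_-}{x}.
\end{equation}
If $\ep$ is real and $U_-=\overline{U_+}$ for real $x$, this is \eqref{profile} for $u=U_+/\sqrt x$. We introduce
\[
 z_\pm=\frac{U_\pm'}{U_\pm},\quad \Gamma_\pm=\frac{\zeta_\pm-z_\pm}{\zeta_\pm+z_\pm},\quad v=\frac{z_+-z_-}{2i},\quad j=\rho v,\quad p=\frac1j ,
\]
so that $v$ and $j$ now refer to the variable $x$. Note that $v=1+O(|\Gamma|)$ is a holomorphic function of $\Gamma=(\Gamma_+,\Gamma_-)$ near $0$. From $\rho'=(z_++z_--1/x)\rho$ and the Riccati equations for $z_\pm$ we get
\begin{equation}\label{flux}
 j'=-\frac jx+2\ep\rho(1-\rho M).
\end{equation}
For small $\Gamma$ and $p\ne0$, system \eqref{Usys} is therefore equivalent, up to the symmetry $U_\pm\mapsto c^{\pm1}U_\pm$, to
\begin{equation}\label{fs}
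\begin{aligned}
 \Gamma_\pm'&=-2\zeta_\pm\Gamma_\pm-F_\pm, &\qquad F_\pm&=\frac{(1+\Gamma_\pm)^2}{2\zeta_\pm}\Bigl(\frac\nu{x^2}+\ep\rho N_\pm\Bigr),\\
 p'&=2\ep(1-p)+F_0, & F_0&=\frac px+2\ep\Bigl(1-\frac1v\Bigr)p+2\ep\Bigl(\frac M{v^2}-1\Bigr),
\end{aligned}
\end{equation}
where $\rho=1/(pv)$. For real $\ep$ we call a solution \emph{real} if $\Gamma_-=\overline{\Gamma_+}$ and $p\in\R$ on the real axis. Deleting the terms in $1/x$ and $1/x^2$ gives the \emph{flat system}, whose real solutions are rescaled solutions of \eqref{flat}.

The parameters will range over
\[
 \mathcal P=\bigl\{(\ep,L)\in\C\times(0,\infty):\ |\arg\ep|<\pi/3,\ \ \ep_L/2<|\ep|<\ep_\ast\bigr\},\quad\text{where }\ep_L=L^{-3/5}.
\]
Here $\ep_\ast$ is a small constant, so $L$ is large. On $\mathcal P$ we have
\begin{equation}\label{sizes}
 L^{-1}\le C|\ep|^{5/3}\ \text{ and }\ \ell:=L\re\ep\ge\tfrac12|\ep|L\ge\tfrac14L^{2/5}.
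\end{equation}
In this section constants depend only on $\alpha$, $\lambda$, $\omega$, and $n$.

In \eqref{fs} the variable $p$ is slow and $\Gamma$ is fast. The fast eigenvalues are close to $\mp2i$, so Fenichel's theorem does not apply on the real axis. They become hyperbolic along tilted rays, and this gives the outer solution.

\begin{lem}\label{outer}
If $\ep_\ast$ is small, then for $(\ep,L)\in\mathcal P$ system \eqref{fs} has a solution $(\Gamma^\out,p^\out)$, holomorphic in the sector $\{|\arg(x-L+1/(20|\ep|))|<\pi/12\}$, with the following properties.
\begin{enumerate}
\item We have $p^\out(L)=2$, $|\Gamma^\out|\le C|\ep|$, and $|p^\out-1-e^{2\ep(L-x)}|\le C|\ep|^{1/2}$.
\item The value $\Gamma^\out(L)$ is continuous on $\mathcal P$ and holomorphic in $\ep$.
\item For real $\ep$ the solution is real, and $(\rho,z_+)\to(1,ik/m)$ as $x\to+\infty$.
\item For fixed real $\ep$, the translate $(\Gamma^\out,p^\out)(L+\cdot)$ converges uniformly as $L\to\infty$ to a solution of the flat system that also satisfies the third item.
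\end{enumerate}
\end{lem}
\begin{proof}
Take $\delta\in[|\ep|/2,2|\ep|]$, and let $\Sigma$ be the closed sector $|\arg(x-x_0)|\le\pi/12$ with vertex $x_0=L-1/(20\delta)$. Set $p_0=1+e^{2\ep(L-x)}$. On $\Sigma$ we have $|x|\ge L/2$ and $2\ep(L-x)=\xi_0-\xi$, with $|\xi_0|\le1/5$ and $|\arg\xi|\le5\pi/12$. If $|\im(\xi_0-\xi)|\le\pi/2$, then $\re p_0\ge1$. Otherwise
\[
 \re(\xi_0-\xi)\le\tfrac15-\bigl(\tfrac\pi2-\tfrac15\bigr)\tan\tfrac\pi{12}<-\tfrac16 .
\]
Hence $1/7\le|p_0|\le3$ on $\Sigma$.

Consider the functions that are continuous on $\Sigma$, holomorphic inside, and lie in the ball
\[
 \max\{\delta^{-1/2}\sup|\Gamma|,\ \sup|p-p_0|\}\le1/14 .
\]
On this ball define a map $(\Gamma,p)\mapsto(\tilde\Gamma,\tilde p)$ by
\[
 \tilde\Gamma_\pm(x)=\int_x^{x+e^{\pm i\pi/12}\infty}e^{2\zeta_\pm(t-x)}F_\pm(t)\,dt,\qquad
 \tilde p(x)=p_0(x)+\int_L^xe^{2\ep(t-x)}F_0(t)\,dt .
\]
The rays in the first integral lie in $\Sigma$, and $\re(\zeta_\pm e^{\pm i\pi/12})\le-1/5$. So $|\tilde\Gamma_\pm|\le C\sup|F_\pm|$. In the second integral we go from $L$ to $x_0$ and then straight to $x$. The first leg has length at most $1/(10|\ep|)$ and a bounded kernel, and on the second leg the kernel is at most $e^{-|\ep||x-t|/2}$. So $|\tilde p-p_0|\le C|\ep|^{-1}\sup|F_0|$.

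By \eqref{sizes}, the size and Lipschitz constant of $F_\pm$ on the ball are $O(|\ep|)$, and those of $F_0$ are $O(|\ep|^{3/2})$. The map therefore preserves the ball and contracts by a factor $C|\ep|^{1/2}$. Its fixed point solves \eqref{fs} and satisfies the first item.

The fixed points for two values of $\delta$ agree on the smaller sector, by uniqueness. We may thus keep $\delta$ fixed as $\ep$ varies locally. After translation by $L$, the contraction is holomorphic in $\ep$ and continuous in $(\ep,L)$, up to and including $L=\infty$. This gives the second item and the convergence in the fourth. Reality follows from uniqueness.

It remains to find the limit as $x\to+\infty$, for finite or infinite $L$. If $x_i\to+\infty$, then the sets $\Sigma-x_i$ exhaust $\C$. By Montel's theorem a subsequence of the corresponding translates converges to a bounded entire solution of the flat system, which is constant by Liouville's theorem. For this constant, \eqref{flux} gives $S(\rho)=0$, so $\rho=1$ and $z_+^2=-k^2/m^2$. Since $z_+$ is close to $i$, it equals $ik/m$.
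\end{proof}

The inner solution will be needed at some complex points as well. Put $T_L=\ep_LL-\frac14\log L$. Given $(\ep,L)\in\mathcal P$, we call $X$ an \emph{admissible endpoint} if $X=L$, or if $\ep=\ep_L$ and $X=L+i\tau$ with $0\le\tau\le T_L$. With $\phi=(2n+1)\pi/4$, define
\[
 E(x)=\frac Lx\,e^{2\ep(x-L)}\ \text{ and }\ \gamma_\pm(x)=e^{\pm2i\phi-2\zeta_\pm x}.
\]

\begin{lem}\label{inner}
If $\ep_\ast$ is small, then for $(\ep,L)\in\mathcal P$ system \eqref{Usys} has a solution with $U_\pm=O(|x|^{n+1/2})$ at the origin that continues holomorphically along $(0,X]$ for every admissible $X$. Its variables $(\Gamma^\inn,p^\inn)$ have the following properties.
\begin{enumerate}
\item We have $p^\inn(L)=2$, and $|\rho|\le1/L$ on $(0,\frac9{10}X]$.
\item On $[\frac9{10}X,X]$ we have $|\Gamma^\inn|\le|\ep|^{1/2}$ and
\begin{equation}\label{inner_est}
 Ep^\inn=E+1+O(|\ep|^{1/12}),\qquad \Gamma_\pm^\inn=\gamma_\pm e^{\chi_\pm}+O(|\ep E|+L^{-1}),
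\end{equation}
where $\chi_\pm$ are uniformly bounded and continuous in $(x,\ep,L)$.
\item The value $\Gamma^\inn(L)$ is continuous on $\mathcal P$ and holomorphic in $\ep$. For real $\ep$ we have $U_-=\overline{U_+}$ on $(0,L]$.
\end{enumerate}
\end{lem}
\begin{proof}
We proceed in four steps.

\emph{Step 1: Elementary bounds.} Write $x_1=\frac9{10}X$ and $I=[x_1,X]$. For admissible $X$ we have $\re(\ep X)=\ell$ and $|\gamma_\pm(X)|\le L^{-1/2}$. In particular $\re(\zeta_\pm X)>0$. The quantity $g=\max_I\max_\pm|\gamma_\pm|$ satisfies
\begin{equation}\label{g}
 g\le L^{-9/20}\le C|\ep|^{3/4}\ \text{ and }\ |\ep|Lg\le L^{-1/20}\le C|\ep|^{1/12}.
\end{equation}
For the second bound, use $|\ep|L=L^{2/5}$ if $\ep=\ep_L$, and $g=e^{-9\ell/5}$ if $X=L$. Next, $|E(tX)|$ is comparable to $e^{-2\ell(1-t)}$, so for $x\in I$
\begin{equation}\label{E}
 |E(x)|\le\tfrac{10}9,\qquad \int_{x_1}^x|\ep E|\,|dt|\le C|E(x)|,\qquad \re E(x)\ge-\tfrac12 .
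\end{equation}
The last inequality is clear if $X\ne L$, since then $\arg E=O(L^{-1/5})$. If $X=L$ and $\re E<0$, then $2|\im\ep|(L-x)\ge\pi/2$, and hence $|E|\le\frac{10}9e^{-\pi/(2\sqrt3)}<\frac12$.

\emph{Step 2: The core.} Let $|\Lambda-1|\le1/4$ and $B=(L/\Lambda)^{1/2}e^{-\ep L}$. With $\mu_\pm=1\mp i\ep$, the linear part of \eqref{Usys} has the solution $\Phi_\pm=(2\pi\mu_\pm x)^{1/2}J_n(\mu_\pm x)$. Let $K_\pm(\cdot,t)$ be its solution with value $0$ and derivative $1$ at $t$, and let $w(x)=\min\{1,|x|\}^{n+1/2}$. For $t\in(0,x]$ and $x\in(0,x_1]$ we have
\[
 |\Phi_\pm(x)|\le Cw(x)|e^{\zeta_\pm x}|\ \text{ and }\ |K_\pm(x,t)|\,w(t)\le Cw(x)|e^{\zeta_\pm(x-t)}|,
\]
and the same bounds hold for the $x$-derivatives when $|x|\ge1$. These follow from the standard asymptotics of Bessel functions \cite{Olver}, on writing $K_\pm$ in terms of $J_n$ and $Y_n$ for $|t|\le1$ and in terms of Hankel functions for $|t|\ge1$. We solve
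\[
 U_\pm(x)=B\Phi_\pm(x)+\ep\int_0^xK_\pm(x,t)\,(\rho N_\pm U_\pm)(t)\,dt
\]
in a ball $|U_\pm|\le C_1|B|w|e^{\zeta_\pm x}|$. In this ball $|\rho|\le CLe^{-\ell/5}\le1/L$. The integral term has relative size and Lipschitz constant at most $CL^2e^{-\ell/5}\le1/L$, by \eqref{sizes}. So there is a unique solution, holomorphic in $(\ep,B)$. The iteration also converges in a small sector at the origin, so different endpoints $X$ give continuations of the same germ.

At $x_1$, Hankel's expansion gives
\[
 U_\pm=Be^{\mp i\phi+\zeta_\pm x_1}\bigl(1+\gamma_\pm+O(L^{-1})\bigr),\qquad
 U_\pm'=\zeta_\pm Be^{\mp i\phi+\zeta_\pm x_1}\bigl(1-\gamma_\pm+O(L^{-1})\bigr).
\]
Setting $P=Ep$, we conclude that
\begin{equation}\label{start}
 \Gamma_\pm(x_1)=\gamma_\pm(x_1)+O(L^{-1}),\qquad P(x_1)=\Lambda+O(g+L^{-1}),\qquad |E(x_1)|\le L^{-1}.
\end{equation}

\emph{Step 3: The approach to the front.} We continue along $I$ for as long as
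\begin{equation}\label{boot}
 |\Gamma|\le|\ep|^{1/2}\ \text{ and }\ |P-E-\Lambda|\le1/8 .
\end{equation}
Then $1/8\le|P|\le3$ by \eqref{E}. Hence $j=E/P=O(|E|)$, and $j'=O(|\ep E|)$ by \eqref{flux}. Expanding $F_\pm$ in $\Gamma$ gives
\[
 F_\pm=\ep j\,(a_\pm+c_\pm\Gamma_\mp+d_\pm\Gamma_\pm)+O(|\ep^2E|+L^{-2}),
\]
with bounded coefficients that do not depend on $x$. The terms with $a_\pm$ and $c_\pm$ are nonresonant, and we remove them by setting
\[
 W_\pm=\Gamma_\pm+\ep j\Bigl(\frac{a_\pm}{2\zeta_\pm}\pm\frac{c_\pm}{4i}\Gamma_\mp\Bigr).
\]
Since $\zeta_+-\zeta_-=2i$, we find that
\[
 W_\pm'=-(2\zeta_\pm+\ep d_\pm j)W_\pm+O(|\ep^2E|+L^{-2}).
\]
Put $\chi_\pm(x)=-\ep d_\pm\int_{x_1}^xj\,dt$, which is bounded by \eqref{E}. We have $|e^{-2\zeta_\pm(x-t)}|\le1$ for $t\in[x_1,x]$. Duhamel's formula, \eqref{E}, and \eqref{start} then yield the estimate for $\Gamma_\pm$ in \eqref{inner_est}. In particular $|\Gamma|\le C|\ep|^{3/4}$.

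The slow equation gives
\[
 (P-E)'=2\ep\Bigl(1-\frac1v\Bigr)P+2\ep E\Bigl(\frac M{v^2}-1\Bigr)+\frac Ex=O\Bigl(|\ep|g+\frac{|\ep|}L+|\ep^2E|+\frac{|E|}L\Bigr).
\]
Integrating and using \eqref{sizes} and \eqref{g}--\eqref{start}, we obtain $|P-E-\Lambda|\le C|\ep|^{1/12}$. Both inequalities in \eqref{boot} have been strictly improved, so the solution and these estimates extend to all of $I$.

\emph{Step 4: Normalization.} At $X=L$ we have $p(L)=1+\Lambda+O(|\ep|^{1/12})$. By Rouch\'e's theorem, $p(L)-2$ has exactly one zero in the disk $|\Lambda-1|<1/4$. It is simple and equals $1+O(|\ep|^{1/12})$. This zero is continuous on $\mathcal P$ and holomorphic in $\ep$, and by uniqueness it is real for real $\ep$. This choice of $\Lambda$ gives all three items.
\end{proof}

\section{Arbitrary twist and the winding of the mismatch}\label{sec_wind}

We now match the two solutions. Define
\[
 D(\ep,L)=\Gamma_+^\inn(L)-\Gamma_+^\out(L)\quad\text{for }(\ep,L)\in\mathcal P .
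\]
This function is continuous, holomorphic in $\ep$, and bounded by $1$. For real $\ep$ both solutions are real and have $p(L)=2$, so they coincide exactly when $D=0$. The first two lemmas describe $D$ on two edges of a real parameter region.

\begin{lem}\label{edge_flat}
There are arbitrarily small $\ep_0>0$ such that $D(\ep_0,L)$ has a nonzero limit as $L\to\infty$.
\end{lem}
\begin{proof}
By Theorem \ref{no_front} we may choose an arbitrarily small $\ep_0$ whose value of $b$ is not in $\mathcal F$. By \eqref{inner_est}, for $-L/10\le t\le0$ the inner solution at $L+t$ satisfies
\[
 |\Gamma|\le C(e^{2\ep_0t}+L^{-9/20}),\qquad C^{-1}e^{2\ep_0t}\le j\le Ce^{2\ep_0t},\qquad \rho\le2/3 .
\]
Along any sequence $L\to\infty$, a subsequence of these translates converges to a real solution of the flat system on $(-\infty,0]$. After undoing the scaling, this solution tends to $Z_-$, so it lies on the branch of the unstable curve with $\rho>0$. Along it $j$ increases to the value $1/2$ at $t=0$. These facts determine it uniquely, and so $\Gamma^\inn(L)$ converges.

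The outer solution converges by Lemma \ref{outer}. If the limit of $D$ were zero, the two limiting solutions would join into an orbit from $Z_-$ to $Z_+$ with $v>0$ and $0<\rho<2$. That orbit would be a front, contrary to the choice of $\ep_0$.
\end{proof}

On the other edge the inward wave dominates. On the real axis it is far smaller than the errors in Section \ref{sec_small}, so we measure it at the complex point $L+iT_L$.

\begin{lem}\label{edge_core}
For large $L$ we have $D(\ep_L,L)=\exp\bigl(-2(\ep_L+i)L+\chi(L)\bigr)$, where $\chi$ is bounded and continuous.
\end{lem}
\begin{proof}
Write $\ep=\ep_L$ and $T=T_L\le L^{2/5}$, so that $\ep T\to0$. The segment from $L$ to $L+iT$ lies in the sector of Lemma \ref{outer}, and on it both solutions are within $o(1)$ of $(\Gamma,p)=(0,0,2)$. Let $q=(q_+,q_-,q_0)$ be the inner solution minus the outer one at $L+i\tau$. Since $|\gamma_+(L+iT)|=L^{-1/2}$ and $\ep=L^{-3/5}$, Lemmas \ref{outer} and \ref{inner} give
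\begin{equation}\label{top}
 q_+(T)=\gamma_+(L+iT)\,e^{\chi_+(L+iT)}\bigl(1+O(L^{-1/10})\bigr).
\end{equation}
In particular the two solutions differ, and $q$ never vanishes. Subtracting the two copies of \eqref{fs}, we get
\[
 \frac{dq_\pm}{d\tau}=\pm2q_\pm+O(\ep|q|)\ \text{ and }\ \frac{dq_0}{d\tau}=O(\ep|q|).
\]
At $\tau=0$ we have $q_0=0$ and $|q_-|=|q_+|$, so $Q=|q_-|^2+|q_0|^2-2|q_+|^2$ is negative there. At any zero of $Q$ we would have $dQ/d\tau\le(-8+C\ep)|q_+|^2<0$. Hence $Q<0$ on $[0,T]$, and $dq_+/d\tau=(2+O(\ep))q_+$. It follows that
\[
 q_+(T)=D(\ep,L)\,e^{2T+o(1)},\quad\text{while}\quad \gamma_+(L+iT)=\gamma_+(L)\,e^{2T+o(1)} .
\]
Together with \eqref{top}, this gives $D(\ep,L)=\gamma_+(L)e^{\chi_+(L+iT)}(1+o(1))$. The last factor is continuous in $L$, and taking its principal logarithm finishes the proof.
\end{proof}

Between the two edges we use only holomorphy.

\begin{lem}\label{jensen}
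Let $\ep_0<\ep_\ast$ be as in Lemma \ref{edge_flat}. There is a constant $C$, depending on $\ep_0$, with the following property. If $L$ is large and $D(\cdot,L)$ has no zero in $[\ep_L,\ep_0]$, then a continuous argument of $D(\cdot,L)$ changes by at most $CL^{9/10}$ between the endpoints.
\end{lem}
\begin{proof}
The open disk with diameter $[(\ep_L/2)^{3/2},\ep_\ast^{3/2}]$ lies in the right half-plane. Each of its points $w$ therefore satisfies $(w^{2/3},L)\in\mathcal P$. Let $s\mapsto w(s)$ be the increasing real affine map from the unit disk onto this disk, and put $f(s)=D(w(s)^{2/3},L)$. The interval $[\ep_L,\ep_0]$ corresponds to an interval $[s_1,s_0]$, where
\[
 1-s_0\ge c\ \text{ and }\ 1+s_1\ge c\,\ep_L^{3/2}=cL^{-9/10}
\]
for some $c>0$ independent of $L$. By Lemma \ref{edge_flat} we may also assume that $|f(s_0)|\ge c$.

With $\vartheta=\arg f(s_0)$, set
\[
 G(s)=\tfrac12\bigl(e^{-i\vartheta}f(s)+e^{i\vartheta}\overline{f(\bar s)}\bigr).
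\]
This function is holomorphic in the unit disk, with $|G|\le1$ and $G(s_0)\ge c$. For $s\in[s_1,s_0]$ we have
\[
 0\le\frac{s_0-s}{1-s_0s}=1-\frac{(1-s_0)(1+s)}{1-s_0s}\le1-\tfrac12c^2L^{-9/10}.
\]
Suppose that $G$ has $N$ zeros in $[s_1,s_0]$. Dividing by their Blaschke factors and applying the maximum principle gives $c\le(1-\frac12c^2L^{-9/10})^N$, so $N\le CL^{9/10}$. On the real axis $G=\re(e^{-i\vartheta}f)$, and so the argument of $f$ changes by at most $\pi(N+1)$.
\end{proof}

These three lemmas force the mismatch to vanish.

\begin{thm}\label{zeros}
There are pairs $(\ep,L)\in\mathcal P$, with $\ep>0$ arbitrarily small, such that $D(\ep,L)=0$.
\end{thm}
\begin{proof}
Take $\ep_0$ from Lemma \ref{edge_flat} and $L_0$ large. Suppose that $D$ has no zero in the simply connected set
\[
 \{(\ep,L):\ L\ge L_0,\ \ep_L\le\ep\le\ep_0\}.
\]
Then it has a continuous argument $\Theta$ there. As $L\to\infty$, Lemma \ref{edge_flat} gives $\Theta(\ep_0,L)=O(1)$, and Lemma \ref{edge_core} gives $\Theta(\ep_L,L)=-2L+O(1)$. By Lemma \ref{jensen} these two values differ by at most $CL^{9/10}$, which is impossible for large $L$.
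\end{proof}

It remains to return to the original variables.

\begin{proof}[Proof of Theorem \ref{main}]
Take a sequence of real zeros $(\ep,L)$ of $D$ with $\ep\to0$, and let $b_l$ be the corresponding values of $b$. For each zero, the inner and outer solutions join into a real solution of \eqref{Usys} on $(0,\infty)$. Then $u_l(r)=U_+(mr)/\sqrt{mr}$ is a bounded solution of \eqref{profile}, with $b_l|u_l|^2<1$. The bounded function $u_le^{in\theta}$ solves a semilinear Poisson equation away from the origin. The singularity at the origin is removable, and the function is smooth by elliptic regularity. Lemma \ref{outer} gives the limits in \eqref{spiral}, which proves the first item.

For $0<x\le L$, Lemma \ref{inner} shows that $\rho<1$, so that
\begin{equation}\label{flux_int}
 r\im(\bar u_lu_l')=\int_0^rs\,|u_l|^2S(|u_l|^2)\,ds
\end{equation}
is positive there. For $x\ge L$ we have $j=1/p^\out>0$. This proves the second item.

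For the third, put $r_l=L/m$. Then $b_lr_l$ is comparable to $\ep L$, which tends to infinity by \eqref{sizes}. On $[\frac9{10}L,L]$ we have $E=e^{2\ep(x-L)}+O(1/(\ep L))$. Lemmas \ref{outer} and \ref{inner} therefore give
\[
 \rho=\frac1{1+e^{2\ep(L-x)}}+o(1)=\frac12+\frac12\tanh\bigl(m\ep(r-r_l)\bigr)+o(1),
\]
uniformly for $r\ge0$. By \eqref{eps_b} we may replace $m\ep$ by its leading term, because $\tanh((1+o(1))s)-\tanh s\to0$ uniformly in $s\in\R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_cgl}]
Here $\lambda(b)=1-b$, $\omega(b)=-\beta b$, and $\Omega'=\alpha-\beta$. If $\alpha\neq\beta$, then Theorem \ref{main} applies, and $k^2=1-b_l$ takes infinitely many values. If $\alpha=\beta$, then $S=0$. The identity \eqref{flux_int}, which holds for every smooth profile, gives $\im(\bar uu')=0$. This is incompatible with \eqref{spiral}, where $k\ne0$.
\end{proof}

\end{document}
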